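# Deciding Non-Structural Subtype Entailment with Small Counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that entailment between subtyping constraints is decidable in the presence of a least and a greatest type. This answers a question of Pottier and of Trifonov and Smith (1996), which is Problem 16 of the TLCA list. The result holds for finite, regular and arbitrary types, over any finite set of constructors with covariant and contravariant arguments. For a single binary constructor, as in the TLCA formulation, the problem is coNEXPTIME-complete. The PSPACE-completeness conjectured by Henglein and Rehof therefore fails unless PSPACE = NEXPTIME. We analyse an inclusion by projecting a closed counterexample through the constraints. We then show that a long counterexample can be rearranged into a shorter one.

## 1. Introduction

Type inference with subtyping produces large sets of inequalities between types. To simplify them, one needs to know when an inequality follows from the others. This is well understood for *structural* subtyping, where comparable types have the same shape. It is much harder for *non-structural* subtyping, where a least type $\bot$ and a greatest type $\top$ can be compared with types of any shape.

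In this paper, we consider the corresponding decision problem. Given a finite set $C$ of inequalities and two terms $A_+$ and $A_-$, does every solution of $C$ satisfy $A_+\le A_-$? The question goes back to [15, 19], and it is listed as open in [17]. We prove that it is decidable for every finite signature (Theorem 9.1). It is coNEXPTIME-complete when exactly one constructor has arguments, provided that it has at least two (Theorem 9.2).

### Local reasoning on a closed counterexample.

Lepigre and Raffalli [8] prove an inclusion between types by naming a hypothetical counterexample with a choice operator. Their local subtyping rules follow this closed object and its projections, so that free variables never appear. The cycles of a proof are summarised by matrices and are checked separately, by a descent argument.

Our argument resembles this method but concerns entailment, which [8] does not consider. Our counterexample is a closed type consisting of a single path. Its projections give closed bounds on the terms of $C$, and the unknowns of $C$ can then be eliminated (Section 3). What remains is a condition on one word (Section 4), which we treat separately using matrices and descent. No theorem of [8] is needed.

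### Overlaps and rearrangements.

The condition on the word is not regular. Indeed, two projections of the counterexample may bound the same variable from opposite sides, and two suffixes of the word must then be compared. Removing a factor changes these comparisons, so ordinary pumping is unsound.

We instead cut the word at many places at once, and glue the pieces back along a symmetry of the comparisons (Section 5). With one constructor, this gives an exponential bound on a shortest counterexample (Section 6). With several constructors, it gives a computable bound (Section 7).

### Overlaps as memory.

The same comparisons can force many factors of the word to be suffixes of one exponentially long table. A counterexample can thus consult this table repeatedly, which yields the matching lower bound (Section 8).

### Related work.

The order on recursive types is that of Amadio and Cardelli [1]. Pottier [15] and Trifonov and Smith [19] gave sound but incomplete tests for entailment. Henglein and Rehof proved that structural entailment is coNP-complete for finite types and PSPACE-complete for recursive types [4, 5]. For the non-structural problem they proved PSPACE-hardness, and conjectured PSPACE-completeness.

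The closest work is that of Niehren and Priesnitz. They isolated a PSPACE-complete fragment [11], and they characterised the problem for one constructor using automata and word equations [12]. The use of path automata comes from [5], and the observation that overlaps are the obstacle comes from [12]. Our Proposition 4.5 is a characterisation of the same kind for arbitrary signatures. Su, Aiken, Niehren, Priesnitz and Treinen [18] showed that the first-order theory is undecidable in general, and decidable when all the constructors are at most unary (see also [16]). To our knowledge, no decision procedure for unrestricted entailment was known in the presence of a binary constructor, and no lower bound beyond PSPACE.

Several of our tools are standard. Lemma 3.2 adapts the construction of solutions from closed constraint sets [13, 14, 19]. The tree of Section 6 is the mirror image of the failure function of Knuth, Morris and Pratt [7], and its irreducible positions are analogous to those of [6]. Repeated subtrees in trees of bounded height are familiar from the theory of tree-depth [10]. Recognising malformed encodings with a small automaton goes back to Meyer and Stockmeyer [9].

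## 2. Types and constraints

In this section, we state the problem and associate a finite automaton with each of its instances.

**Convention 2.1.** The signs $+$ and $-$ are denoted $\eta,\kappa$ and are multiplied as usual. For a relation $R$, we write $R^+$ for $R$ and $R^-$ for its converse. We let $\bot^+=\top^-=\bot$ and $\bot^-=\top^+=\top$.

**Definition 2.2.** A *signature* is a finite set of *constructors*. Each has a finite, possibly empty, set of *directions*, one for each argument. A direction $d$ belongs to a unique constructor $\mathrm{hd}(d)$ and has a sign $\mathrm{sg}(d)$. The sign of a word of directions is the product of the signs of its letters. A *head* is a constructor, $\bot$ or $\top$. Heads are ordered by $\bot\le h\le\top$, distinct constructors being incomparable.

For instance, $\times$ has two positive directions, while $\to$ has a negative and a positive one.

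**Definition 2.3.** A *type* $t$ is a possibly infinite tree. It has a head $\mathrm{hd}(t)$, and a child $t.d$ for each direction $d$ of that head. We write $t.\theta$ for the subtree at a path $\theta$. A type is *regular* if it has finitely many distinct subtrees. We write $t\le t'$ if
$$\mathrm{hd}(t.\theta)\le^{\mathrm{sg}(\theta)}\mathrm{hd}(t'.\theta)$$
for every path $\theta$ that exists in both types.

This is the usual partial order. It is the greatest relation for which $t\le t'$ implies $\mathrm{hd}(t)\le\mathrm{hd}(t')$ and, when the heads are equal, $t.d\le^{\mathrm{sg}(d)}t'.d$ for all their directions $d$.

**Definition 2.4.** *Terms* are finite expressions built from heads and variables. An *instance* consists of a finite set $C$ of inequalities between terms, and of two terms $A_+$ and $A_-$. We fix a *domain*, which consists of the finite types, of the regular types or of all types. The entailment $C\models A_+\le A_-$ holds if every solution $\rho$ of $C$ in the domain satisfies $\rho(A_+)\le\rho(A_-)$.

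We now fix an instance and denote by $\mathcal N$ the set of its subterms.

**Definition 2.5.** Let $\sqsubseteq$ be the least preorder on $\mathcal N$ that contains $C$, and such that $A\sqsubseteq B$ implies $A.d\sqsubseteq^{\mathrm{sg}(d)}B.d$ when $A$ and $B$ both have head $\mathrm{hd}(d)$. We say that $C$ is *consistent* if $A\sqsubseteq B$ implies $\mathrm{hd}(A)\le\mathrm{hd}(B)$ for all non-variable terms $A$ and $B$.

Every solution of $C$ satisfies all the inequalities of $\sqsubseteq$. Hence $C$ is consistent if it has a solution.

**Definition 2.6.** The set of *states* is $Q=\mathcal N\times\{+,-\}$, and we let $n=|Q|$.

- There is a *transition* $(A,\eta)\xrightarrow{d}(B.d,\eta\,\mathrm{sg}(d))$ whenever $A\sqsubseteq^\eta B$ and $B$ has head $\mathrm{hd}(d)$.
- The state $(A,\eta)$ *accepts* a head $h$ if $h\le^\eta\mathrm{hd}(B)$ for every non-variable $B$ with $A\sqsubseteq^\eta B$.
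- The states $(A,+)$ and $(B,-)$ are *linked* to each other if $A\sqsubseteq B$.

## 3. Local bounds

We will now determine when closed bounds can be imposed on a solution of $C$.

**Definition 3.1.** A *bound* is a pair $(q,g)$ of a state $q=(A,\eta)$ and a finite type $g$. A solution $\rho$ *satisfies* it if $g\le^\eta\rho(A)$. Bounds are projected using the following rule.
$$\frac{(q,g)\qquad q\xrightarrow{d}q'\qquad \mathrm{hd}(g)=\mathrm{hd}(d)}{(q',g.d)}$$

A solution that satisfies the premise satisfies the conclusion, since $g\le^\eta\rho(A)\le^\eta\rho(B)$ for the term $B$ giving the transition.

**Lemma 3.2.** *Let $C$ be consistent and let $\mathcal B$ be a finite set of bounds closed under projection. Some solution of $C$ satisfies $\mathcal B$ if and only if:*

- **(B1)** *$q$ accepts $\mathrm{hd}(g)$ for all $(q,g)\in\mathcal B$;*
- **(B2)** *$g\le g'$ for all $((A,+),g)$ and $((B,-),g')$ in $\mathcal B$ with $A\sqsubseteq B$.*

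*This solution can be chosen regular. It can be chosen finite if $C$ has a finite solution.*

*Proof.* The conditions are clearly necessary, so let us assume them. An *item* is a term of $\mathcal N$ or a subtree of a type occurring in $\mathcal B$, the two kinds being kept disjoint. We define a relation $\lhd$ on items. It is $\sqsubseteq$ between terms and $\le$ between types. Moreover, $g\lhd B$ if $((A,+),g)\in\mathcal B$ for some $A\sqsubseteq B$, and $A\lhd g$ if $((B,-),g)\in\mathcal B$ for some $B\sqsupseteq A$. Inspecting the cases gives two properties.

1. If $I\lhd J$ are not variables then $\mathrm{hd}(I)\le\mathrm{hd}(J)$. If both heads are $\mathrm{hd}(d)$ then $I.d\lhd^{\mathrm{sg}(d)}J.d$. This uses consistency, (B1) and closure under projection.
2. If $I\lhd A\lhd J$ and $A$ is a term then $I\lhd J$. This uses (B2) when $I$ and $J$ are types.

For a set of items $X$, let $X^\downarrow$ consist of the non-variable items $I$ such that $I\in X$, or $I\lhd A$ for some *term* $A\in X$. We define $X^\uparrow$ dually. A *gap* is a pair $(X,Y)$ of sets of items with $X\times Y\subseteq{\lhd}$. By (2), the pair $(X^\downarrow,Y^\uparrow)$ is then also a gap. We define a type $T(X,Y)$ for each gap, corecursively.

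- If all the heads in $X^\downarrow$ are $\bot$, it is $\bot$.
- Otherwise, if all the heads in $Y^\uparrow$ are $\top$, it is $\top$.
- Otherwise, by (1), some constructor $f$ occurs as a head in both sets. Their other heads are $\bot$ and $\top$ respectively. The type then has head $f$. Let $X_d$ and $Y_d$ consist of the $d$-children of the items of head $f$ in $X^\downarrow$ and in $Y^\uparrow$. The $d$-child is $T(X_d,Y_d)$ if $d$ is positive, and $T(Y_d,X_d)$ if it is negative.

These types are regular, as there are finitely many gaps.

If $X^\downarrow\subseteq X'^\downarrow$ and $Y^\uparrow\supseteq Y'^\uparrow$ then $T(X,Y)\le T(X',Y')$. Indeed, the heads are ordered and the inclusions pass to the children, so coinduction applies. An induction on the finite type $g$ also shows that $g\in X^\downarrow$ implies $g\le T(X,Y)$, and that $g\in Y^\uparrow$ implies $T(X,Y)\le g$.

Let $\rho(x)=T(\{x\},\{x\})$ for every variable $x$. We have $\rho(A)=T(\{A\},\{A\})$ for all $A\in\mathcal N$, by induction on $A$. The cases of $\bot$ and $\top$ follow from (1). If $A$ has head $f$ then the third clause applies, and by (1) and (2) the gap defining the $d$-child has the same closures as $(\{A.d\},\{A.d\})$. By (2) and the previous paragraph, $\rho$ solves $C$ and satisfies $\mathcal B$.

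Finally, suppose that $\rho(x)$ has an infinite path $d_0d_1\cdots$, and let $\eta_k=\mathrm{sg}(d_0\cdots d_{k-1})$. At depth $k$, both sides of the gap have an item of head $\mathrm{hd}(d_k)$ in their closure, and it arises from such an item at the previous depth. König's lemma gives infinite sequences $(I_k)$ and $(J_k)$ of items arising from one another in this way, starting in $\{x\}^\downarrow$ and $\{x\}^\uparrow$. A finite type only gives rise to its own children, so all these items are terms. By induction on $k$, *every* solution $\rho'$ of $C$ then satisfies
$$\rho'(I_k)\le^{\eta_k}\rho'(x).d_0\cdots d_{k-1}\le^{\eta_k}\rho'(J_k),$$
which forces the middle type to have head $\mathrm{hd}(d_k)$. Hence $C$ has no finite solution. ∎

## 4. Counterexamples as words

An inequality between types can only fail at a finite path. We will now describe the paths at which an entailment fails.

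**Convention 4.1.** A word $w=d_0\cdots d_{L-1}$ has *positions* $0,\dots,L$. We write $w[i,j)$ for $d_i\cdots d_{j-1}$, $w_i$ for the suffix $w[i,L)$, and $\epsilon$ for the empty word. A word has *period* $\ell$ if its letters at distance $\ell$ are equal.

**Definition 4.2.** A *candidate* is a word of directions $w$ with two *end heads* such that $h_+\not\le^{\mathrm{sg}(w)}h_-$. For each *side* $\kappa\in\{+,-\}$, we let $h_\kappa(i)=\mathrm{hd}(d_i)$ for $i<L$, and $h_\kappa(L)=h_\kappa$.

Let $S_\kappa(i)$ be the set of states reached from $(A_\kappa,\kappa)$ by reading $w[0,i)$. The *configuration* at position $i$ is
$$c_i=\bigl(S_+(i),\,S_-(i),\,\mathrm{sg}(w[0,i))\bigr).$$
A position $e$ *$\kappa$-meets* a position $p$ if a state of $S_\kappa(e)$ is linked to a state of $S_+(p)\cup S_-(p)$. It *meets* $p$ if this holds for some $\kappa$.

The configurations form a deterministic automaton with $V=2^{2n+1}$ states. Meeting is symmetric, and it only depends on the two configurations.

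**Definition 4.3.** A candidate is a *witness* if the following hold.

- **(W1)** Every state of $S_\kappa(i)$ accepts $h_\kappa(i)$.
- **(W2)** No position meets itself.
- **(W3)** If $e$ $\kappa$-meets $p$, and $\theta$ is a common prefix of $w_e$ and $w_p$ with $p+|\theta|<L$, then $h_\kappa(e+|\theta|)=\mathrm{hd}(d_{p+|\theta|})$.

**Lemma 4.4.** *In a candidate, the states of $S_\kappa(i)$ have sign $\eta=\kappa\,\mathrm{sg}(w[0,i))$, and $h_\kappa(i)\ne\bot^\eta$. If (W1) holds and one of these states has a transition in direction $d$, then $h_\kappa(i)=\mathrm{hd}(d)$. If moreover $i<L$, then $S_\kappa(i+1)\neq\emptyset$.*

*Proof.* The sign is given by Definition 2.6. For $i<L$ the head is a constructor, and for $i=L$ we have $h_\kappa\not\le^\eta h_{-\kappa}$. In both cases it is not $\bot^\eta$. Acceptance gives $h_\kappa(i)\le^\eta\mathrm{hd}(d)$, which must thus be an equality. Finally, a state with a transition in direction $d$ has one in every direction of $\mathrm{hd}(d)$. ∎

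**Proposition 4.5.** *If $C$ has a solution in the domain, then $C\not\models A_+\le A_-$ if and only if there is a witness.*

*Proof.* Let $\langle\alpha,h\rangle^\eta$ be the finite type with head $h$ at path $\alpha$, in which every node $\pi$ off this path is the leaf $\bot^{\eta\,\mathrm{sg}(\pi)}$. We have $\langle\alpha,h\rangle^\eta\le^\eta t$ whenever $t$ has head $h$ at $\alpha$. Moreover, $\langle\alpha,h\rangle^+\le\langle\alpha',h'\rangle^-$ holds exactly when the heads are correctly ordered at every common prefix of $\alpha$ and $\alpha'$.

It follows that $\rho(A_+)\not\le\rho(A_-)$ if and only if, for some candidate, $\rho$ satisfies the two bounds $((A_\kappa,\kappa),\langle w,h_\kappa\rangle^\kappa)$. Their closure under projection consists of the bounds
$$\bigl((A,\eta),\langle w_i,h_\kappa\rangle^\eta\bigr)\qquad\text{with }(A,\eta)\in S_\kappa(i),$$
and of bounds $((A,\eta),\bot^\eta)$, which cannot violate (B1) or (B2). We apply Lemma 3.2 to this set. Condition (B1) is exactly (W1).

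For (B2), we first consider two linked states at the same position. They have opposite signs, so they come from different sides. Comparing their types at the end of the path requires $h_+\le^{\mathrm{sg}(w)}h_-$, which is false. This case thus amounts to (W2).

We now consider linked states at positions $p<e$, the one at $e$ coming from side $\kappa$. At a common prefix $\theta$, the requirement is $h_\kappa(e+|\theta|)\le^\eta\mathrm{hd}(d_{p+|\theta|})$, where $\eta=\kappa\,\mathrm{sg}(w[0,e+|\theta|))$. By Lemma 4.4 this means equality, which is (W3) for $p<e$. The instances of (W3) with $p>e$ only compare letters, so they follow by symmetry. ∎

**Example 4.6.** Let $C=\{x\le f(y),\ f(x)\le y\}$ with $f$ unary and covariant, and consider the query $x\le y$. Position 1 meets position 0 on both sides. Hence both end heads must be $f$, by (W3) if $L>0$ and by (W1) if $L=0$. There is no witness, so the entailment holds.

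For $C=\{x\le y\times y,\ x\times x\le y\}$ the same positions meet, but the path "left, right" avoids the overlap. The entailment fails for $x=(\bot\times\top)\times\bot$ and $y=x\times\top$.

## 5. Rearranging a word

We now introduce the operation used to shorten witnesses. The end heads are fixed. Positions carry *labels* $s_0,\dots,s_L$, which form the run of a deterministic automaton and determine the configurations. In Section 6, the labels will simply be the configurations.

**Definition 5.1.** A *walk* is a sequence of positions $i_0,\dots,i_{L'}$ such that $s_{i_0}=s_0$ and $i_{L'}=L$, and such that $i_k<L$ and $s_{i_{k+1}}=s_{i_k+1}$ for all $k<L'$. Its *word* is $w'=d_{i_0}\cdots d_{i_{L'-1}}$. It *respects* a binary relation $X$ on positions if
$$X(i_k+1,i_l+1)\iff X(i_{k+1},i_{l+1})\qquad\text{for all }k,l<L'.$$

Position $k$ of $w'$ has label $s_{i_k}$. Hence $w'$ is a candidate, and it inherits (W1) and (W2) from $w$.

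**Definition 5.2.** A family of relations $(X_r)$, defined on the positions of every word, is *recursive* if $X_r(e,p)$ is determined by $r$, by the letters at $e$ and $p$ and, when $e,p<L$, by the values $X_{r'}(e+1,p+1)$. Here, position $L$ carries a special end letter.

**Example 5.3.** We write $p\preceq e$ if $w_e$ is a prefix of $w_p$, and $p\prec e$ if moreover $p\neq e$. We have
$$p\preceq e\iff e=L,\ \text{ or }\ e,p<L\text{ and }d_p=d_e\text{ and }p+1\preceq e+1.\tag{1}$$
This relation is thus recursive. It orders the positions as a tree with root $L$, and $p\prec e$ implies $p<e$.

**Lemma 5.4.** *If a walk respects a recursive family, then $X_r(k,l)$ holds in $w'$ if and only if $X_r(i_k,i_l)$ holds in $w$.*

*Proof.* By downward induction on $k$. The letters agree. If $k,l<L'$, then $X_{r'}(k+1,l+1)$ in $w'$ is equivalent to $X_{r'}(i_{k+1},i_{l+1})$ in $w$, and hence to $X_{r'}(i_k+1,i_l+1)$. ∎

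**Lemma 5.5.** *Let $\sigma$ be a permutation of the positions that preserves labels and fixes $L$. The equations $i_0=\sigma(0)$ and $i_{k+1}=\sigma(i_k+1)$ define a walk without repetition, which respects every relation preserved by $\sigma$. If the map $i\mapsto\sigma(i+1)$ has a cycle, then $L'<L$.*

*Proof.* This map is defined except at $L$, it is injective, and $\sigma(0)$ is not in its image. The sequence can thus neither repeat nor enter a cycle, and it ends at $L$. The remaining claims are immediate. ∎

**Lemma 5.6.** *There is a computable function $\Gamma$ with the following property. Consider a rooted tree of height at most $H$, whose nodes have at most $N$ colours and whose leaves are the positions $0,\dots,L$. If $L\ge\Gamma(N,H)$, it has a colour-preserving automorphism $\sigma$ such that $i\mapsto\sigma(i+1)$ has a cycle.*

*Proof.* Suppose first that, for every $r$, no node has $r^2+1$ isomorphic child subtrees with $r$ leaves each. By induction on $h$, the subtrees of height at most $h$ then have at most $z_h$ leaves and fall into at most $y_h$ isomorphism classes, where
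$$z_0=1,\qquad y_0=N,\qquad z_{h+1}=y_hz_h^3,\qquad y_{h+1}=N(z_h^2+1)^{y_h}.$$
Taking $\Gamma(N,H)=z_H$, we thus obtain $r^2+1$ isomorphic sibling subtrees with $r$ leaves each.

We call their leaves *marked*. Using fixed isomorphisms, we denote them $(a,o)$, where $a$ names a subtree and $o$ one of its $r$ leaves. Any permutation of the names induces an automorphism that fixes the unmarked positions.

We start from any $o_0$. For $k=0,\dots,r-1$, we choose a name $b_k\notin\{b_0,\dots,b_{k-1}\}$ such that the first marked position after $(b_k,o_k)$ exists, and is some $(a_{k+1},o_{k+1})$ with $a_{k+1}\notin\{a_1,\dots,a_k\}$. Taking the next marked position is injective, so at most $k+1+kr\le r^2$ names are excluded. The choice is thus possible.

There are $j<j'\le r$ with $o_j=o_{j'}$. We send $a_k$ to $b_k$ for $j<k<j'$, and $a_{j'}$ to $b_j$. This partial injection extends to a permutation of the names. For the induced $\sigma$, iterating $i\mapsto\sigma(i+1)$ leads from $(b_j,o_j)$ through $(b_{j+1},o_{j+1}),\dots,(b_{j'-1},o_{j'-1})$ and back to $(b_j,o_j)$. ∎

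## 6. Short witnesses for one constructor

In this section, $f$ is the only constructor with directions. Constants are allowed.

We fix a witness $w$. A side $\kappa$ is *hard* if $h_\kappa\ne f$, and at least one side is. A pair $(e,p)$ is *hard* if $e$ $\kappa$-meets $p$ for a hard side $\kappa$. Since all the letters have head $f$, condition (W3) says exactly that
$$\text{no hard pair }(e,p)\text{ satisfies }p\prec e.\tag{2}$$
Let $m$ be the last position at which a hard side has a state.

**Lemma 6.1.** *A chain for $\preceq$ contained in $[0,m]$ has at most $n$ elements.*

*Proof.* Let $q_0,\dots,q_m$ be a run on $w[0,m)$ starting from $(A_\kappa,\kappa)$, with $\kappa$ hard. It is enough to show that $p\prec e\le m$ implies $q_p\ne q_e$.

Otherwise, as $w[p,p+m-e)=w[e,m)$, the state $q_{p+m-e}$ belongs to $S_\kappa(m)$. It has a transition, since $p+m-e<m$. By Lemma 4.4, we get $S_\kappa(m+1)\ne\emptyset$ if $m<L$, and $h_\kappa=f$ if $m=L$. Both are impossible. ∎

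We first deal with the part of the word after $m$.

**Lemma 6.2.** *If $L-m>V$, there is a witness of length $O(nV)$.*

*Proof.* We use the following fact. If a finite or infinite word has period $\delta$, and has a factor of length $\delta+\ell$ with period $\ell$, then it has period $\ell$. Indeed, two letters at distance $\ell$ can be moved into that factor by a multiple of $\delta$.

Choose $m<b<b'\le m+V+1$ with $c_b=c_{b'}$, and let $\beta=w[b,b')$ and $\ell=|\beta|$. Write $w_{b'}=\beta^j\gamma$, where $\beta$ is not a prefix of $\gamma$. We define a position $i\le m$ by cases.

- If $w_m$ does not have period $\ell$, we take $i=m$.
- Otherwise, let $i^*$ be least such that $w_{i^*}$ has period $\ell$, and take $i=\max(i^*-1,0)$. The positions $i^*,i^*+\ell,\dots$ form a chain, so $m-i\le n\ell$ by Lemma 6.1.

Deleting factors between equal configurations shortens $w[0,i)$ to a word $u$ of length less than $V$. We obtain $\gamma'$ from $\gamma$ by keeping its first $\ell$ letters (all of them if it is shorter) and shortening the rest in the same way. Let
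$$w'=u\;w[i,b)\;\beta^k\gamma',\qquad m'=|u|+m-i,$$
where $k$ is least with $k\ell\ge m'+\ell$. This is the word of a walk, and it has length $O(nV)$. It remains to check (2).

Suppose that $(e,p)$ is a hard pair of $w'$ with $p\prec e$. We have $e\le m'$, and $w'_p$ has period $\delta=e-p\le m'$. As it contains $\beta^k$, it also has period $\ell$. Hence $w[m,b')$ has period $\ell$ and $\gamma'$ is a prefix of $\beta^\omega$. The latter forces $\gamma=\gamma'$ to be a proper prefix of $\beta$, so $w_m$ has period $\ell$.

We are thus in the second case. The position $p$ cannot precede the copy of $i^*$, because the letter before $i^*$, if any, was kept and breaks the period. So $p$ and $e$ are copies of positions $\bar p,\bar e\in[i^*,m]$ that form a hard pair of $w$.

The words $w'_p$ and $w_{\bar p}$ are prefixes of the same infinite word of period $\ell$. By the initial fact, with $\delta$ and $\ell$ exchanged, this word has period $\delta$. Hence $\bar p\prec\bar e$, which contradicts (2) for $w$. ∎

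From now on, $w$ is a *shortest* witness.

**Definition 6.3.** The *shifts* of a position $e$ form the set $\mathrm{Sh}(e)=\{e-p\mid p\preceq e\}$. By (1), this set grows with $e$. A position $e\in[1,m]$ is a *break* if $\mathrm{Sh}(e-1)\ne\mathrm{Sh}(e)$. A *plateau* is a maximal interval of $[0,m]$ on which $\mathrm{Sh}$ is constant.

**Definition 6.4.** The *matrix* of a word consists of its sign and of the Boolean $Q\times Q$ matrix recording the states that it connects. There are at most $M=2^{n^2+1}$ matrices.

Two words with the same matrix have the same effect on every configuration.

**Lemma 6.5.** *A plateau contains at most $M$ children of any given node of the tree $\preceq$.*

*Proof.* Let $p_0$ be the first position of the plateau, and let $\Delta=\mathrm{Sh}(p_0)$. If the claim fails, the plateau contains siblings $p<p'$ such that $w[p_0,p)$ and $w[p_0,p')$ have the same matrix. For every $\delta\in\Delta$, these two words also occur at $p_0-\delta$. Hence $c_{p-\delta}=c_{p'-\delta}$.

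The subtrees rooted at $p$ and $p'$ are $p-\Delta$ and $p'-\Delta$. Every position of the former is followed by $w[p,p')$, so translation by $p'-p$ is an isomorphism between them, by (1). Exchanging them gives an automorphism $\sigma$ of $\preceq$ that preserves configurations and fixes $L$.

We claim that $\sigma$ fixes every position strictly between $p$ and $p'$. Otherwise some $\delta\in\Delta$ satisfies $0<\delta<p'-p$. Since $\delta\in\mathrm{Sh}(p+\delta)$, the position $p+\delta<p'$ is then a proper ancestor of $p$. This is impossible, as the parent of $p$ comes after $p'$.

The positions $p,\dots,p'-1$ therefore form a cycle of $i\mapsto\sigma(i+1)$. Lemma 5.5 gives a shorter word, which satisfies (2) by Lemma 5.4. This contradicts minimality. ∎

**Lemma 6.6.** *Every node has at most $W=(nM+2)^n$ children in $[0,m]$.*

*Proof.* The *height* of a position is the height of its subtree. It is non-decreasing along the word by (1), and it is less than $n$ on $[0,m]$. Let $m_j$ be the last position of $[0,m]$ of height at most $j$, so that $m_{n-1}=m$.

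A position $p$ with parent $e$ is *irreducible* if $p=0$ or $d_{p-1}\ne d_{e-1}$. Let $r_j$ count the irreducible positions whose parent is at most $m_j$. We have $r_0=0$.

We first show that $[0,m_j]$ contains at most $nr_j$ breaks. A break $e$ has a descendant that is not preceded by the letter $d_{e-1}$. The branch between them thus contains an irreducible position whose parent is at most $e$. Each such position has at most $n$ ancestors in $[0,m]$, which proves the claim. By Lemma 6.5,
$$\text{every node has at most }M(nr_j+1)\text{ children in }[0,m_j].\tag{3}$$

We now bound $r_{j+1}-r_j$. Let $p$ be irreducible, with a parent $e\in(m_j,m_{j+1}]$. We move the pair $(p,e)$ to the right, one step at a time, for as long as its second component is less than $m_{j+1}$ and is the parent of the first. We stop at a pair $p'\prec e'$, where $e'$ has height $j+1$. This pair determines $(p,e)$, which is recovered by moving left while the preceding letters agree. There are two cases.

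- The position $e'$ is the parent of $p'$, and so $e'=m_{j+1}$. As $p'\le m_j$, there are at most $M(nr_j+1)$ such pairs by (3).
- The parent of $p'$ is some $e''\prec e'$, and so $e''\le m_j$. Then $p'$ is irreducible. Otherwise (1) would give $p'-1\prec e''-1\prec e'-1$, whereas $e'-1$ is the parent of $p'-1$. Since $p'$ has at most one ancestor of height $j+1$, there are at most $r_j$ such pairs.

Hence $r_{j+1}\le 2r_j+M(nr_j+1)$, which gives $r_j+1\le(nM+2)^j$. We conclude using (3) with $j=n-1$. ∎

**Theorem 6.7.** *If only one constructor has directions, a shortest witness has length $2^{O(n^4)}$.*

*Proof.* By Lemma 6.2 we may assume $L-m\le V$. The positions of $[0,m]$ then form a forest with at most $VW$ roots, at most $n$ levels and branching at most $W$. Hence $L\le V+nVW^n$, and $W=2^{O(n^3)}$. ∎

## 7. Short witnesses for arbitrary signatures

With several constructors, (W3) can also fail in the middle of the word. To control such failures, we first arrange that the constructor at each position is determined by an automaton.

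**Lemma 7.1.** *If there is a witness, then some witness is accepted by a partial deterministic automaton $\mathcal A$ with at most $V^2$ states, called labels, such that:*

1. *the label of a position determines its configuration;*
2. *all the transitions leaving a label $s$ have the same constructor $\mathrm{out}(s)$;*
3. *every accepted word is a candidate satisfying (W1) and (W2), for the same end heads.*

*Proof.* It is enough to label a witness deterministically, in such a way that the label at $i<L$ determines $\mathrm{hd}(d_i)$. We then keep only the transitions used by this witness, and make its last label the only accepting one.

Let $m$ be the last position at which either side has a state. By Lemma 4.4, $c_i$ determines $\mathrm{hd}(d_i)$ for $i<m$. If $m=L$ we can use the configurations as labels, so we assume $m<L$. No state at $m$ has a transition, and so $c_m\ne c_i$ for $i<m$.

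Call $\delta>0$ *pending* if some $e\le m$ meets $e-\delta$ and $w[e,m)=w[e-\delta,m-\delta)$. Choose a pending $\delta$ and a position $r\ge m$ with $w[m,r)=w[m-\delta,r-\delta)$, so that $r$ is maximal. If nothing is pending, let $r=m$.

If $r<L$, we truncate $w$ to length $r+1$ and choose any end heads that make it a candidate. The result is a witness, since neither a state nor a comparison of (W3) reaches position $r+1$. We may thus assume $L\le r+1$.

If nothing is pending, the configurations again suffice. Otherwise, let $\tilde c_i$ be the run of the configuration automaton in which every transition to $c_m$ is redirected to $c_{m-\delta}$. We have $\tilde c_i=c_i$ for $i<m$, and $\tilde c_i=\tilde c_{i-\delta}$ for $m\le i\le r$. Moreover, (W3) gives $\mathrm{hd}(d_i)=\mathrm{hd}(d_{i-\delta})$ for $m\le i<L$. Hence $\tilde c_i$ determines $\mathrm{hd}(d_i)$, and we use the labels $(c_i,\tilde c_i)$. ∎

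We fix such an automaton, with $N\le V^2$ labels. We write $s\theta$ for the label reached from $s$ by reading $\theta$, if there is one. In the rest of this section, *bounded* means bounded by a computable function of $N$.

**Definition 7.2.** For labels $s$ and $t$, the *clash language* $K_{s,t}$ consists of the words $\theta$ such that $\mathrm{out}(s\theta)$ and $\mathrm{out}(t\theta)$ are defined and different.

A clash language is prefix-free, since $s\theta$ and $t\theta$ have no outgoing letter in common. Together with the empty language, these languages are closed under the derivatives $d^{-1}K=\{\theta\mid d\theta\in K\}$.

**Definition 7.3.** Let $\mathcal K$ be a finite family of prefix-free languages closed under derivatives. For $K\in\mathcal K$, we write $e\equiv_K p$ if $w_e$ and $w_p$ have a common prefix in $K$. Two positions are *$\mathcal K$-twins* if they have the same label and their suffixes have the same prefixes in $\bigcup\mathcal K$.

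The family $(\equiv_K)$ is recursive, and it is respected by every walk that only jumps between twins. In particular, Lemma 5.4 applies when the factor between two twins is repeated. We will distinguish two cases, using the family $\mathcal K_0$ of clash languages.

**Lemma 7.4.** *If an accepted witness has no $\mathcal K_0$-twins $p\prec e$, there is a witness of bounded length.*

*Proof.* Along a chain for $\preceq$, the set of clash languages containing a prefix of the current suffix is monotone. Two positions of the chain with the same set and the same label are twins. Chains thus have at most $D=N(N^2+1)$ elements. Let $w$ be a shortest accepted witness whose chains have at most $D$ elements.

We form a tree whose inner nodes are the suffixes of $w$ and its factors in $\bigcup\mathcal K_0$, ordered by the prefix relation. Each position is attached as a leaf under its own suffix. The height is at most $D+N^2$. We colour a leaf with its label, and an inner node $\theta$ with the partial function $s\mapsto s\theta$.

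Let $Y_\kappa(e,p)$ state that some common prefix $\theta$ of $w_e$ and $w_p$ has $p+|\theta|<L$ and $h_\kappa(e+|\theta|)\ne\mathrm{hd}(d_{p+|\theta|})$. This relation is recursive, and (W3) says that it fails whenever $e$ $\kappa$-meets $p$.

Such a word $\theta$ is either $w_e$ or a word of $K_{s_e,s_p}$, so it is a node. Hence $Y_\kappa(e,p)$ holds exactly when $e$ and $p$ have a common inner ancestor $\theta$, other than the parent of $p$, such that
$$\mathrm{out}(s_p\theta)\ne\begin{cases}h_\kappa&\text{if }\theta\text{ is the parent of }e,\\ \mathrm{out}(s_e\theta)&\text{otherwise.}\end{cases}$$
Similarly, $p\preceq e$ means that the parent of $e$ is an ancestor of $p$. Every automorphism thus preserves $Y_+$, $Y_-$ and $\preceq$, and fixes $L$.

If $L$ reached the bound of Lemma 5.6, then Lemmas 5.5 and 5.4 would give a shorter accepted witness whose chains still have at most $D$ elements. ∎

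**Lemma 7.5.** *If an accepted witness has $\mathcal K_0$-twins $e_1\prec e_2$, there is a witness of bounded length.*

*Proof.* Let $w$ be this witness and let $\beta=w[e_1,e_2)$. The words $w^{(k)}=w[0,e_1)\,\beta^k\,w_{e_1}$ are accepted. Since $w_{e_1}$ has period $|\beta|$, they are prefixes of $R=w[0,e_1)\beta^\omega$. In particular, $f=\mathrm{out}(s_L)$ is defined. We define hard sides and hard pairs as in Section 6, using this $f$.

A side with a state at $e_1$ has states all along $R$, so its end head is $f$ by Lemma 4.4. Call a label *live* if some hard side has a state in it. In any accepted word, we denote by $m$ the first position whose label is not live. In $w$ we have $0<m\le e_1$.

*Step 1: absence of clashes.* We show that $w$ has the following property.

- **(C1)** If $e$ meets $p$, then $w_e$ and $w_p$ have no common prefix in $K_{s_e,s_p}$.

Suppose that $\theta$ is such a prefix. By symmetry we may assume that $p<e$ and that $e$ $\kappa$-meets $p$. Condition (W3) forces $\theta=w_e$ and $h_\kappa=\mathrm{out}(s_p\theta)\ne f$. So $\kappa$ is hard and $e<e_1$. As a suffix of $\theta$, the word $w_{e_1}$ belongs to a clash language. Since $e_1$ and $e_2$ are twins, it is a prefix of the shorter word $w_{e_2}$, which is absurd.

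By Lemma 5.4, every $w^{(k)}$ satisfies (C1). Note also that, for an accepted word satisfying (C1), condition (W3) is equivalent to (2).

*Step 2: certificates.* Let $E_t$ be the set of words that lead from $t$ to a non-live label, while none of their proper prefixes does. Let
$$F_{t,t',s}=\{\theta\in E_t\mid t'\theta=s\}\cdot E_s.$$
These languages are prefix-free. Adding them to $\mathcal K_0$ gives a family $\mathcal K_1$ closed under derivatives. A *certificate* is an accepted word satisfying (C1) and the following two conditions.

- **(C2)** There are $\mathcal K_1$-twins $b<b'$ with $m\le b$.
- **(C3)** For every live label $s$, one of the following holds:
  - (a) no hard pair $(e,p)$ satisfies $e\equiv_{F_{s_e,s_p,s}}p$;
  - (b) there is $m_s\in[m,b]$ such that $w[m,m_s)\in E_s^*$ and $m\not\equiv_{E_s}m_s$.

We show that $w^{(k)}$ is a certificate for large $k$. Let $s$ be live, and suppose first that $R_m=z^\omega$ with $z\in E_s$. We claim that (a) holds in $R$, and hence in its prefixes.

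Otherwise, the common prefix is $R[e,m)\,z$. The position $p'=p+m-e$ has the live label $s$, so $p'<m$ and $p<e$. Both $z$ and $R[p',m)$ are prefixes of $R_{p'}$ in $E_s$, so they are equal. Hence $R_{p'}=R_m$ and $R_p=R_e$. This gives $p\prec e$ in $w$, contradicting (2).

Suppose now that $R_m$ is not of this form. If it has no prefix in $E_s$, we take $m_s=m$. If it has the prefix $z\in E_s$, we take $m_s=m+j|z|$, where $z^j$ is the largest power of $z$ that is a prefix of $R_m$. In both cases $R[m,m_s)\in E_s^*$ and $m\not\equiv_{E_s}m_s$.

Finally, we choose $b\in e_1+|\beta|\mathbb N$ beyond all the $m_s$, and $b'=b+|\beta|$. The word $R_b=R_{b'}$ has finitely many prefixes in $\bigcup\mathcal K_1$. Hence $b$ and $b'$ are twins in $w^{(k)}$ for large $k$.

*Step 3: a shortest certificate has bounded length.* We form a tree whose inner nodes are $\epsilon$ and the factors of the certificate in $\bigcup\mathcal K_1$. Each position is attached under the longest prefix of its suffix that is a node. The height is at most $|\mathcal K_1|+1$. An inner node is coloured with the languages that contain it. A leaf $i$ is coloured with:

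- its label;
- the result of comparing $i$ with each of the positions $0,m,b,b',L$ and $m_s$;
- if $i\ge m$, the state reached on $w[m,i)$ by the minimal automaton of $E_s^*$, for each live $s$.

The number of colours is bounded. An automorphism preserves the relations $\equiv_K$. It also fixes the listed positions and preserves the intervals between them, so its walk visits them in order. The last component of the colours ensures that the new factor between $m$ and $m_s$ is still in $E_s^*$.

Being twins can be expressed using the labels and the relations $\equiv_K$. By Lemma 5.4, the word of the walk is thus a certificate. Lemmas 5.5 and 5.6 give the bound.

*Step 4: from a certificate to a witness.* In a shortest certificate, we insert $m$ further copies of the factor between $b$ and $b'$. Let $w$ now denote the result. It has bounded length and $|w_b|\ge m$. It satisfies (C1) and (C3) by Lemma 5.4, so it remains to check (2).

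Suppose that $(e,p)$ is a hard pair with $p\prec e$. We have $e<m$. Let $\delta=e-p$, let $s$ be the live label $s_{m-\delta}$, and let $z=w[m-\delta,m)\in E_s$. By (1), $w_m$ is a prefix of $z\,w_m$, and hence of $z^\omega$. As $|w_m|\ge\delta$, the word $w[e,m)\,z$ is a common prefix of $w_e$ and $w_p$. It belongs to $F_{s_e,s_p,s}$, so (a) fails and (b) holds.

Since $E_s$ is prefix-free, the prefix $w[m,m_s)\in E_s^*$ of $z^\omega$ is a power of $z$. As $|w_{m_s}|\ge|w_b|\ge\delta$, the suffix $w_{m_s}$ starts with $z$. Thus $m\equiv_{E_s}m_s$, which contradicts (b). ∎

**Theorem 7.6.** *For every signature, the length of a shortest witness is bounded by a computable function of $n$.*

*Proof.* We apply Lemma 7.1, and then Lemma 7.4 or Lemma 7.5. ∎

## 8. Lower bound

We now fix a signature containing a constructor $f$ with two distinct directions $d$ and $d'$, of any signs. We will reduce the following NEXPTIME-complete problem [2, 3] to non-entailment.

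The input consists of a finite set of tiles, a horizontal and a vertical compatibility relation, and tiles $t_0,\dots,t_{k-1}$. The question is whether the $2^k\times2^k$ square has a compatible tiling whose first row starts with $t_0,\dots,t_{k-1}$.

**Definition 8.1.** We use an alphabet consisting of the tiles, two bits, and the symbols $\#$ and $!$. A *cell* is a tile followed by a $2k$-bit address, giving a row and a column. A *list* is a non-empty sequence of cells followed by $\#$. Its addresses must be consecutive in row-major order and end with the last address. A word is *well-formed* if it has the form
$$\lambda_1\cdots\lambda_{4^k}\;!\;\lambda,$$
where the $\lambda_i$ and $\lambda$ are lists such that:

1. the first cells of the $\lambda_i$ run through all the addresses in column-major order;
2. the first tiles of $\lambda_i$ and $\lambda_{i+1}$ are vertically compatible when they are in the same column;
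3. the list $\lambda$ starts at the first address, and it satisfies the horizontal and initial conditions.

A word is *faithful* if it has no suffix $t\theta$ and factor $t'\theta$ with $t$ and $t'$ distinct tiles.

**Lemma 8.2.** *There is a tiling if and only if there is a faithful well-formed word.*

*Proof.* We show that a well-formed word is faithful exactly when each $\lambda_i$ is a suffix of $\lambda$. If $\lambda_i$ is not, the last tile at which they differ contradicts faithfulness.

Conversely, suppose that each $\lambda_i$ is a suffix of $\lambda$, and consider a suffix $t\theta$ and a factor $t'\theta$. If $\theta$ contains $!$ then it occurs only once, so $t=t'$. Otherwise $t\theta$ is a suffix of $\lambda$, and its only $\#$ is its last letter. Then $t'\theta$ is a suffix of a list, hence of $\lambda$, and again $t=t'$.

When all the lists are suffixes of $\lambda$, conditions (1) to (3) say exactly that $\lambda$ describes a tiling. ∎

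Let $\Phi$ be the prefix-free regular language of the words that contain exactly one $!$ and end with the first $\#$ after it.

**Lemma 8.3.** *A nondeterministic automaton for the words of $\Phi$ that are not well-formed can be built in polynomial time.*

*Proof.* The shape of the cells and lists, the required first and last addresses, the absence of overflow, and the tile conditions are each checked by a deterministic automaton of polynomial size. These automata can be complemented.

To detect a wrong increment, the automaton guesses a cell and a bit index. It records this bit, and whether all the less significant bits are 1 in the relevant order. It then checks the same bit in the next cell, or in the first cell of the next list. We take the union of all these automata and intersect it with $\Phi$. ∎

**Theorem 8.4.** *In each of the three domains, entailment is coNEXPTIME-hard.*

*Proof.* We encode letters by distinct words of the same length in $\{dd,d'd'\}^*$, and we write $\bar v$ for the code of a word $v$. Codes have positive sign. We build two automata of polynomial size over the directions of $f$, each with one initial state.

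- The automaton $\mathcal A_+$ contains a deterministic automaton for $\bar\Phi$. Its accepting state has no transition, while all its other states, including a sink, have transitions in every direction. For each tile $t$ we add a state $x_t$ without transitions. It is entered nondeterministically whenever the code of a letter $t$ is completed.
- The automaton $\mathcal A_-$ has a component that can read every word. It also has states $y_t$ reached exactly by the words $\overline{vt}$. Its *error* states are reached exactly by the codes of the words of Lemma 8.3, and by the words of $\bar\Phi$ followed by one direction.

By duplicating states, we may assume that all the words reaching a given state have the same sign $\eta$. Such a state of $\mathcal A_\kappa$ is given the sign $\kappa\eta$. In particular, $x_t$ is positive and $y_t$ is negative.

We use the states as variables, and $A_\kappa$ is the initial state of $\mathcal A_\kappa$. The set $C$ contains the following inequalities, where $\eta$ is the sign of $x$.

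- For each transition $x\xrightarrow{a}x'$, it contains $x\le^\eta B$. The term $B$ has head $f$, with $B.a=x'$ and $B.a'=\top^{\eta\,\mathrm{sg}(a')}$ for $a'\ne a$.
- For each error state $x$, it contains $x\le^\eta\bot^\eta$.
- For all distinct tiles $t$ and $t'$, it contains $x_t\le y_{t'}$.

Sending each variable of sign $\eta$ to $\bot^\eta$ gives a finite solution, so Proposition 4.5 applies in every domain.

Each inequality has a variable on one side, and no term is both a left-hand side and a right-hand side. Hence $\sqsubseteq$ is the union of $C$ and the identity. The set $S_\kappa(i)$ thus consists of the states reached in $\mathcal A_\kappa$, and possibly of $(\top,+)$ or $(\bot,-)$. These two accept every head, have no transition, and are not linked to any reachable state other than an error state.

Consider a witness $w$. The side $-$ always has a state with a transition. By Lemma 4.4, all the letters have head $f$ and $h_-=f$. Hence $h_+\ne f$, so no state of $S_+(L)$ has a transition, and $w$ has a prefix in $\bar\Phi$. An error state only accepts $\bot^\eta$, so none is reached. It follows that $w=\bar v$ with $v$ well-formed. Conversely, every such word satisfies (W1) and (W2) with $h_+=\top$ and $h_-=f$.

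For such a word, $e$ $+$-meets $p$ exactly when $e$ and $p$ follow the codes of distinct tiles. Condition (W3) holds trivially on the side $-$. On the side $+$, it says that $w_e$ is never a prefix of $w_p$ for such a pair. This means that $v$ is faithful. By Lemma 8.2, the entailment fails exactly when there is a tiling. ∎

## 9. Decision algorithm

The algorithm first checks that $C$ has a solution in the domain, since otherwise the entailment holds. By Lemma 3.2 with $\mathcal B=\emptyset$, this amounts to consistency for regular and arbitrary types. For finite types, we also test whether the solution built in that lemma is finite. It is given by a graph on the gaps, so exponential time suffices. The algorithm then searches for a witness.

**Theorem 9.1.** *Non-structural subtype entailment is decidable for finite, regular and arbitrary types, over every finite signature.*

*Proof.* By Proposition 4.5 and Theorem 7.6, it is enough to check (W1), (W2) and (W3) on all the candidates up to a computable length. ∎

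**Theorem 9.2.** *Suppose that exactly one constructor has arguments, and that it has at least two. Then entailment is coNEXPTIME-complete in each of the three domains, whatever the variances. This covers the signatures $\{\times\}$ and $\{\to\}$.*

*Proof.* By Theorem 6.7, we can guess a witness of exponential length. Checking it takes time polynomial in its length and in the size of the instance. Hardness is given by Theorem 8.4. ∎

## 10. Perspectives and Future Work

Two related questions are not settled by these results.

### Complexity with several constructors.

For a signature such as $\{\times,\to\}$, we have shown that entailment is decidable and coNEXPTIME-hard. However, the upper bound obtained from Lemma 5.6 is not elementary. We do not know the exact complexity in this case.

### Existential quantifiers.

Comparing constrained type schemes [19] leads to entailments of the form $C\models\exists\bar y.\,D$. Our lower bound applies to them, but our algorithm does not. A counterexample then involves two different paths with a common suffix, and the rearrangements would need to preserve this suffix.
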